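\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{assumption}[prop]{Assumption}
\newtheorem{example}[prop]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dn}{\overline\nabla}
\newcommand{\dv}{\overline\nabla^{*}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\sE}{\mathscr E}
\newcommand{\sD}{\mathscr D}
\newcommand{\sR}{\mathscr R}
\newcommand{\sL}{\mathscr L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
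\newcommand{\cB}{\mathcal B}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ACE}{\mathcal{ACE}}
\newcommand{\Lf}{\Lambda^{\rightarrow}}
\newcommand{\Lb}{\Lambda^{\leftarrow}}
\newcommand{\If}{I^{\rightarrow}}
\newcommand{\Ib}{I^{\leftarrow}}

\title[Kac's process with singular kernels]{Kac's process with singular collision kernels:\\ large deviations and gradient structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle, with matching bounds on all paths, for the empirical measure and collision flux of Kac's particle system without angular cutoff. It covers all inverse power law potentials in three dimensions, from hard to very soft. The rate function reduces to the energy-dissipation functional of the $\cosh$ gradient structure of the Boltzmann equation, and the chain rule follows for all curves of finite action and Fisher information. The admissible singularity is sharp. For kernels of size $|z|^\gamma\theta^{-(d-1)-2s}$ with $0\le\gamma<2$, the cost of hiding energy in a few fast particles is independent of the duration if $\gamma+2s<2$, grows at least linearly if $\gamma+2s=2$, and is infinite if $\gamma+2s>2$.
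\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The gradient structure of $\cosh$ type attached to a reversible jump process has a probabilistic origin: its energy-dissipation functional measures the large deviations of many independent copies of the process \cite{MPR14,PRST22}. Hoeksema, Rossi and Tse \cite{HRT25} extended the variational theory to singular jump kernels. They showed that it then admits inequivalent notions of solution, and asked whether a distinguished class can be singled out for equations of Boltzmann type.

Singular kernels are the rule for these equations, because long-range potentials produce infinitely many grazing collisions. The natural way to select the functional and the solutions is to go back to the underlying particle system. The purpose of this paper is to determine its large deviations.

\medskip
\paragraph{\bf Kac's process}
Let $d\ge2$. Two velocities with $z=v-v_*\ne0$ collide into
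\[
v'=\tfrac12(v+v_*)+\tfrac12|z|\sigma,\qquad v_*'=\tfrac12(v+v_*)-\tfrac12|z|\sigma,\qquad\sigma\in S^{d-1},
\]
at a rate $B=|z|^\gamma b(\theta)$, where $\theta$ is the angle between $z$ and $\sigma$. Kac's process has generator
\[
\mathcal L_NG(V)=\frac1N\sum_{i<j}\pv\!\int\big(G(V^{ij,\sigma})-G(V)\big)B(v_i-v_j,\sigma)\dd\sigma,
\]
where $V^{ij,\sigma}$ is $V=(v_1,\dots,v_N)$ after the collision of $v_i$ and $v_j$. Throughout, $\pv$ means that one first integrates over the $\sigma$ with a given $\theta$. We start the process from the uniform law $\alpha_N$ on the sphere $\Sigma_N=\{\sum v_i=0,\ \sum|v_i|^2=dN\}$; see Definition~\ref{def:kac}.

\begin{assumption}\label{ass}
We have $\gamma>-\min\{d,4\}$. The Borel function $b\ge0$ is continuous and positive on some nonempty open interval $J\subset(0,\pi)$. For some $\nu\ge0$,
\[
\int_{S^{d-1}}\theta^\nu b(\theta)\dd\sigma<\infty\qquad\text{and}\qquad\beta:=2-\gamma_+-\nu>0 .
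\]
\end{assumption}

\begin{example}
For $d=3$, a repulsive potential $r^{-1/s}$ with $0<s<1$ gives $\gamma=1-4s$ and $b\sim b_0\theta^{-2-2s}$ at $\theta=0$. Assumption~\ref{ass} holds for every such $s$, with $\nu$ slightly larger than $2s$. Integrable $b$ are also allowed.
\end{example}

\paragraph{\bf Known results}
The large deviation results in the literature concern integrable $b$. L\'eonard \cite{Leo95} proved an upper bound. Heydecker \cite{Hey23} proved a lower bound for fluxes with a finite second moment, and showed that L\'eonard's rate function is wrong on some paths that do not conserve energy. Basile, Benedetto, Bertini and Caglioti \cite{BBBC24} proposed a corrected rate function for hard spheres. They proved the upper bound, and the lower bound for the same restricted class and for certain energy-increasing solutions. Related models are studied in \cite{Rez98,BBBO21,BGSS23}. Without cutoff there are laws of large numbers, see \cite{FM25} and its references, but we know of no large deviation bound.

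On the variational side, Erbar \cite{Erb} characterized the Boltzmann equation as a gradient flow for cutoff kernels comparable to $(1+|z|^2)^{\gamma/2}$. Hard spheres are treated in \cite{BBO26}, and the Landau equation, under additional integrability hypotheses, in \cite{CDDW24}.

A lower bound for singular kernels meets three obstacles:
\begin{itemize}
\item Grazing collisions cannot be switched off at finite cost. Changing their rate by any constant factor already costs infinite entropy.
\item There is no uniqueness theory for the Boltzmann equation with a general tilted rate.
\item Along paths of finite cost, energy may escape to infinite velocities and return.
\end{itemize}

\paragraph{\bf Setup and the rate function}
Fix $T>0$. Let $\cP$ be the weakly compact set of probability measures on $\R^d$ with mean zero and second moment at most $d$. The entropy is
\[
\sE(\mu)=\int f\log f\dd v+\tfrac d2\log(2\pi e)\quad\text{if }\mu=f\dd v,\qquad\sE(\mu)=+\infty\quad\text{otherwise}.
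\]
Let $\Omega$ be the locally compact space of collisions $c=(v,v_*,v',v_*')$ with $v'\ne v$. We write $c^\dagger=(v',v_*',v,v_*)$, use $\dagger$ also for the induced action on functions and measures, and set
\[
\dn\varphi(c)=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*).
\]
All functions and measures on $\Omega$ are tacitly invariant under the exchange $c\mapsto(v_*,v,v_*',v')$. The word \emph{symmetric} always refers to $\dagger$.

The empirical measure is $\mu^N_t=\frac1N\sum_i\delta_{v_i(t)}$. The empirical flux $Q^N$ gives mass $1/N$ to each collision $(t,c)$ that occurs, shared equally between the two labellings. The pair $(\mu^N,Q^N)$ lies in the Polish space
\[
\mathbb X=D([0,T];\cP)\times\{\text{nonnegative Radon measures on }[0,T]\times\Omega\},
\]
with the Skorokhod and vague topologies. The typical flux along a curve $\mu$ is
\[
A_\mu=A_{\mu_t}\dd t,\qquad A_{\mu_t}=\tfrac12B\,\mu_t(\mathrm dv)\,\mu_t(\mathrm dv_*)\dd\sigma\quad\text{on }\Omega .
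\]
With $\ell(k)=k\log k-k+1$, put $\Ent(Q|A)=\int\ell(\mathrm dQ/\mathrm dA)\dd A$ if $Q\ll A$, and $+\infty$ otherwise. Put $\Hel(Q,A)=\int(\sqrt{\mathrm dQ}-\sqrt{\mathrm dA})^2$. The time-integrated Fisher information is $\sD_T(\mu)=\Hel(A_\mu,A_\mu^\dagger)$.

We write $(\mu,Q)\in\ACE$ if $\mu$ is continuous, $\Ent(Q|A_\mu)+\sD_T(\mu)<\infty$, and the net flux $j=\frac12(Q-Q^\dagger)$ satisfies
\begin{equation}\label{CE}\tag{\textsf{CE}}
\langle\mu_T,\varphi_T\rangle-\langle\mu_0,\varphi_0\rangle-\int_0^T\langle\mu_t,\partial_t\varphi_t\rangle\dd t=\int\dn\varphi\dd j\qquad\text{for all }\varphi\in C_c^\infty([0,T]\times\R^d).
\end{equation}
The last integral converges absolutely by Lemma~\ref{l:net}.

\begin{mainthm}[Large deviations]\label{T1}
Under Assumption~\ref{ass}, the pairs $(\mu^N,Q^N)$ satisfy the large deviation principle in $\mathbb X$ with speed $N$ and good rate function
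\[
I(\mu,Q)=\begin{cases}\sE(\mu_0)+\Ent(Q|A_\mu)&\text{if }(\mu,Q)\in\ACE,\\+\infty&\text{otherwise.}\end{cases}
\]
\end{mainthm}

The lower bound requires no regularity of $\mu$, no moment of $Q$, and no conservation of energy. Nonequilibrium initial laws proportional to $e^{\sum_ig(v_i)}\alpha_N$, with $g$ continuous and $o(|v|^2)$, are covered by Varadhan's lemma.

\medskip
\paragraph{\bf The gradient structure}
Let $\Psi$ be the Legendre transform of $4(\cosh(\xi/2)-1)$, and let $\bar A_\mu$ be the geometric mean of $A_\mu$ and $A_\mu^\dagger$. Following \cite{PRST22,HRT25,Erb}, set
\[
\sR_T(\mu,j)=\frac12\int\Psi\Big(2\frac{\mathrm dj}{\mathrm d\bar A_\mu}\Big)\dd\bar A_\mu,\qquad
\sL_T(\mu,j)=\sE(\mu_T)-\sE(\mu_0)+\sR_T(\mu,j)+\sD_T(\mu),
\]
with $\sR_T=+\infty$ unless $j\ll\bar A_\mu$.

\begin{mainthm}[Characterization]\label{T2}
Suppose Assumption~\ref{ass} holds. Let $\mu\in C([0,T];\cP)$ have $\sE(\mu_0)+\sD_T(\mu)<\infty$, and let $j=-j^\dagger$ solve \eqref{CE}. Then
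\begin{equation}\label{EDP}
\inf\{I(\mu,Q):Q-Q^\dagger=2j\}=\sE(\mu_0)+\tfrac12\sL_T(\mu,j).
\end{equation}
In particular $\sL_T\ge0$, with equality if and only if $2j=A_\mu-A_\mu^\dagger$. If $\sR_T(\mu,j)<\infty$, then $\mu_t=f_t\dd v$ has finite entropy for every $t$, and the chain rule holds:
\[
\sE(\mu_t)-\sE(\mu_0)=\int_{[0,t]\times\Omega}\dn\log f\dd j .
\]
\end{mainthm}

For $2j=A_\mu-A_\mu^\dagger$, equation \eqref{CE} is the weak form of the homogeneous Boltzmann equation that defines Villani's H-solutions \cite{Vil98}. So the class selected by the particle system is that of all H-solutions with values in $\cP$, and all of them satisfy the entropy balance.

\medskip
\paragraph{\bf The critical singularity}
In \cite{HRT25}, a sufficiently strong singularity makes a jump process sensitive to a boundary. Something similar happens here at $|v|=\infty$. Particles of speed $R$ that carry a fixed share of the energy kick each slow particle at a rate of order $R^{\gamma+2s-2}$, and the sign of this exponent is decisive.

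Let $M_\vartheta$ be the centred Gaussian with covariance $\vartheta\,\mathrm{Id}$, let $M=M_1$, and let $\mathsf d$ be the bounded Lipschitz distance. For $0<\vartheta<1$, the cost of keeping the gas cold is
\[
\mathcal C_T(\vartheta)=\lim_{\delta\downarrow0}\liminf_{N\to\infty}-\frac1N\log\PP\Big(\sup_{t\le T}\mathsf d(\mu_t^N,M_\vartheta)<\delta\Big).
\]

\begin{mainthm}[Threshold]\label{T3}
Let $0\le\gamma<2$ and $0<s<1$. Let $b$ be continuous and positive on $(0,\pi]$, with $\theta^{d-1+2s}b(\theta)\to b_0>0$ as $\theta\to0$. Then, for some $c_0>0$ independent of $T$,
\[
\mathcal C_T(\vartheta)\ \begin{cases}=\frac d2\log\frac1\vartheta&\text{if }\gamma+2s<2,\\[2pt]\ge\frac d2\log\frac1\vartheta+c_0T&\text{if }\gamma+2s=2,\\[2pt]=+\infty&\text{if }\gamma+2s>2.\end{cases}
\]
Hence, for these kernels, the conclusion of Main Theorem~\ref{T1} holds if and only if $\gamma+2s<2$.
\end{mainthm}

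\paragraph{\bf Method}
We do not suppress grazing collisions. We tilt them to the symmetric flux $\bar A_\mu$, which costs only Fisher information and drops out of the relative entropy estimate. This gives a law of large numbers for a class of \emph{regular} pairs.

To approximate an arbitrary pair by regular ones, we first smooth it by a random rotation of collisions that preserves $\theta$. We then move the energy above speed $R$ into a reservoir. All errors are repaired by a right inverse of the collision divergence whose bounds do not depend on $R$. A repair costs $O(\log R)$ per collision, and $o(1/\log R)$ collisions are needed.

Several ingredients have earlier sources. The law of large numbers is a version of Yau's relative entropy method \cite{Yau91}, and tightness uses the Lyons--Zheng decomposition \cite{LZ88}. Gaussian smoothing of collisions at a fixed impact direction is used in \cite{TV99,Erb}. Truncation of fluxes and storage of energy in fast particles appear in \cite{BBBO21,Hey23,BBBC24}. The right inverse is modelled on Bogovski\u\i's operator \cite{Bog79}. Deducing a gradient structure from time reversal of the rate function follows \cite{MPR14,GH23}.

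\medskip
\paragraph{\bf Outlook}
We do not identify the rate function for $\gamma+2s\ge2$. The endpoint $\gamma=-3$ in dimension three and deterministic initial data are also left open.

\medskip
\paragraph{\bf Plan of the paper}
\underline{Section~\ref{s2}} collects basic estimates. \underline{Section~\ref{s3}} proves the upper bound, and \underline{Section~\ref{s4}} the lower bound at regular pairs. \underline{Section~\ref{s5}} contains the approximation result. Main Theorems~\ref{T1} and~\ref{T2} are proved in \underline{Section~\ref{s6}}, and Main Theorem~\ref{T3} in \underline{Section~\ref{s7}}.

\section{Preliminaries}\label{s2}

Assumption~\ref{ass} is in force until Section~\ref{s7}. Note that it implies $|\gamma|<d$. We write $\Phi=|z|^\gamma$ and $\langle v\rangle=(1+|v|^2)^{1/2}$, and $B_R$ is the closed ball of radius $R$. The \emph{moments} of a function on $\R^d$ are its integrals against $1$, $v$ and $|v|^2$.

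\subsection{Collisions}
In the coordinates $v=w+r\sigma_0$, $v_*=w-r\sigma_0$, $v'=w+r\sigma$, the map $\dagger$ exchanges $\sigma_0$ and $\sigma$. Hence the measure
\[
\mathrm dm=\tfrac12b\dd v\dd v_*\dd\sigma
\]
is symmetric. We identify a function $P$ on $\Omega$ with the measure $Pm$. For a density $f$, the flux $A_f$ is then the function $a=\Phi f(v)f(v_*)$.

For $P\in L^1(m)$ define $\dv P$ by $\int\varphi\,\dv P\dd v=\int\dn\varphi\,P\dd m$, that is,
\begin{equation}\label{div}
\dv P(v)=\iint(P^\dagger-P)\,b\dd\sigma\dd v_* .
\end{equation}
It vanishes if $P$ is symmetric, and it has zero moments if $P$ has compact support.

A collision is a rectangle. For an orthonormal pair $e_1,e_2$ and $l_1=|z|\sin\frac\theta2$, $l_2=|z|\cos\frac\theta2$, we have $v'=v+l_1e_1$, $v_*'=v+l_2e_2$ and $v_*=v+l_1e_1+l_2e_2$. Therefore
\begin{equation}\label{rect}
\dn\varphi=-\int_0^{l_1}\!\!\int_0^{l_2}e_1\cdot D^2\varphi(v+u_1e_1+u_2e_2)\,e_2\dd u_2\dd u_1 ,
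\end{equation}
and
\[
|\dn\varphi|\le C\|\varphi\|_{C^2}\,y,\qquad y:=\min\{1,\theta|z|,\theta|z|^2\}.
\]
The integral $\int y^2B\dd\sigma$ is $O(|z|^{\gamma+4})$ for $|z|\le1$ and $O(|z|^{\gamma+\nu})$ for $|z|\ge1$. Using also $y^2\le(\theta|z|)^{2-\gamma_+}$ for $|z|\ge1$, we obtain
\begin{equation}\label{y}
\sup_{\mu\in\cP}\int_{\{\theta\le\delta\}}y^2\dd A_\mu\le C\delta^\beta\quad(0<\delta\le\pi),\qquad
\inf_{\cK\subset\Omega\text{ compact}}\ \sup_{\mu\in\cP}\int_{\Omega\setminus\cK}y^2\dd A_\mu=0 .
\end{equation}
It follows that $\mu\mapsto\int u\dd A_\mu$ is bounded and continuous on $\cP$ whenever $u$ is continuous and $|u|\le Cy^2$.

\subsection{Entropy and Fisher information}
Let $\ell(q|a)=a\,\ell(q/a)$, and let $\Y(x)=|x|\log(1+|x|)$. The functions $\ell(q|a)$ and $a\Y(q/a)$ are jointly convex and $1$-homogeneous, hence subadditive. We use the elementary bounds
\begin{equation}\label{Y}
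\begin{gathered}
\tfrac12\Y(k-1)\le\ell(k)\le2\Y(k-1),\qquad(\sqrt k-1)^2\le\ell(k),\qquad k\le\ell(k)+2\qquad(k\ge0),\\
\Y(x)\le x^2,\qquad\Y(\lambda x)\le\max\{\lambda,\lambda^2\}\Y(x),\qquad\Y(x+x')\le2\Y(x)+2\Y(x').
\end{gathered}
\end{equation}
They give, for $p\ge0$,
\begin{equation}\label{geo}
\ell\big(\sqrt{aa^\dagger}+p\,\big|\,a\big)\le4\big(\sqrt a-\sqrt{a^\dagger}\big)^2+4a\Y(p/a).
\end{equation}
Moreover, for $x\ge0$, $0\le y\le1$ and $K\ge2$,
\begin{equation}\label{young}
xy\log K\le\Y(x)+K(\log K)^2y^2 .
\end{equation}
This is clear for $x\ge K$. For $x\le K$ it follows from $x^2/K\le\Y(x)$ and Young's inequality.

\begin{lemma}\label{l:net}
Let $A=A_\mu$ and $\Ent(Q|A)+\sD_T(\mu)<\infty$. Write $Q\wedge Q^\dagger=kA$ and $Q=(k+x)A$. Then $\Y(k-1)$, $\Y(x)$ and $xy$ are $A$-integrable. In particular, $\int\dn\varphi\dd j=\int\dn\varphi\,x\dd A$ converges absolutely.
\end{lemma}

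\begin{proof}
On $\{k\ge1\}$ we have $\Y(k-1)\le2\ell(k+x)$. On $\{k<1\}$ we have $\Y(k-1)\le4(1-\sqrt k)^2$, and
\[
\int(1-\sqrt k)_+^2\dd A\le\Hel(Q,A)+\Hel(Q^\dagger,A)\le3\Ent(Q|A)+2\sD_T(\mu).
\]
Next, $\Y(x)\le2\Y(k+x-1)+2\Y(k-1)$. The bound on $xy$ follows from \eqref{young} and \eqref{y}. Finally, $2j=xA-(xA)^\dagger$ and $\dn\varphi$ is antisymmetric.
\end{proof}

\begin{lemma}\label{l:fisher}
Let $G=G(v,v_*)>0$ be smooth, and let $L>0$, $\nu\le\alpha\le2$ and $0<\delta\le\pi$. Then
\[
\int_{\{\theta\le\delta\}}\Phi\big(\sqrt G-\sqrt{G^\dagger}\big)^2\dd m\le C\delta^{\alpha-\nu}L^{-\alpha}\iint|z|^{\gamma+\alpha}\big(G+L^2|\nabla\sqrt G|^2\big)\dd v\dd v_* .
\]
\end{lemma}

\begin{proof}
Fix $w,r,\theta$, and average over the pairs $(\sigma_0,\sigma)$ at angle $\theta$. The point at any given position along the arc from $\sigma_0$ to $\sigma$ is uniformly distributed. So the average of $(\sqrt G-\sqrt{G^\dagger})^2$ is at most $\min\{4X,\theta^2|z|^2X'\}$, where $X$ and $X'$ are the spherical means of $G$ and $|\nabla\sqrt G|^2$. This minimum is at most $4(\theta|z|/L)^\alpha(X+L^2X')$. Now integrate.
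\end{proof}

\subsection{The particle system}\label{ss:kac}
Let $N\ge3$. For smooth $G$ we have $|\mathcal L_NG|\le C\sum_{i<j}(1+|v_i-v_j|^{\gamma+1})$ on $\Sigma_N$, and this bound is $\alpha_N$-integrable.

\begin{definition}\label{def:kac}
A \emph{Kac process} is a c\`adl\`ag process $V$ in $\Sigma_N$, with $V_0\sim\alpha_N$, that solves the martingale problem for $\mathcal L_N$ on smooth functions and whose law on each interval $[0,t]$ is invariant under time reversal.
\end{definition}

Such processes exist. The kernels $B\one_{\{\theta,|z|>1/n\}}$ define reversible processes with bounded rates and marginals $\alpha_N$, and their generators converge in $L^1(\alpha_N)$ on smooth functions. These processes are therefore tight by Aldous's criterion, and every limit is a Kac process. Our results hold for any sequence of Kac processes, so uniqueness is not needed.

By \cite[Thm.~II.2.42]{JS}, $V$ has no continuous martingale part, and the compensator of $Q^N$ is $A^N:=A_{\mu^N}$. Let $\varphi\in C_c^\infty([0,T]\times\R^d)$ and $\psi\in C_c([0,T]\times\Omega)$. Let $[\varphi]_s^t$ be the left-hand side of \eqref{CE} for $\mu^N$ on $[s,t]$. With integrals over $(s,t]\times\Omega$, set
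\begin{align*}
\Lf_{s,t}(\varphi,\psi)&=[\varphi]_s^t+\int\psi\dd Q^N-\pv\!\int\big(e^{\dn\varphi+\psi}-1\big)\dd A^N,\\
\Lb_{s,t}(\varphi,\psi)&=-[\varphi]_s^t+\int\psi\dd Q^N-\pv\!\int\big(e^{\dn\varphi+\psi^\dagger}-1\big)\dd A^N .
\end{align*}
The principal values are almost surely finite, since $|v_i-v_j|^{\gamma+2}\in L^1(\alpha_N)$. With $\xi=\dn\varphi+\psi$, It\^o's formula gives
\begin{equation}\label{ito}
\Lf_{s,t}(\varphi,\psi)=\int\xi\dd(Q^N-A^N)-\int(e^\xi-1-\xi)\dd A^N .
\end{equation}
Thus $t\mapsto e^{N\Lf_{s,t}}$ is a stochastic exponential. Since $|\xi|\le Cy$, comparison with the exponential for $2\xi$ and \eqref{y} bound its second moment by $e^{CN}$. So it is a martingale. The quantity $\Lb$ is $\Lf$ for the reversed process. Hence, for bounded $G$,
\begin{equation}\label{mart}
\EE\big[G(V_s)e^{N\Lf_{s,t}}\big]=\int G\dd\alpha_N=\EE\big[G(V_t)e^{N\Lb_{s,t}}\big].
\end{equation}

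We also use the microcanonical Sanov theorem \cite[Thm.~2.2]{BBBC24}: under $\alpha_N$, the empirical measure satisfies the large deviation principle in $\cP$ with the convex good rate function $\sE$. By Varadhan's lemma and convex duality, for $u\in C_b(\R^d)$,
\begin{equation}\label{sanov}
\frac1N\log\int e^{N\langle\mu^N,u\rangle}\dd\alpha_N\to\mathsf p(u):=\sup_{\mu\in\cP}\{\langle\mu,u\rangle-\sE(\mu)\},\qquad\sE(\mu)=\sup_u\{\langle\mu,u\rangle-\mathsf p(u)\}.
\end{equation}

\section{The upper bound}\label{s3}

Define
\[
\If(\mu,Q)=\sE(\mu_0)+\Ent(Q|A_\mu),\qquad\Ib(\mu,Q)=\sE(\mu_T)+\Ent(Q|A_\mu^\dagger),
\]
and, with $U$ ranging over the neighbourhoods of $(\mu,Q)$,
\[
\bar I(\mu,Q)=\sup_U\Big(-\limsup_N\frac1N\log\PP\big((\mu^N,Q^N)\in U\big)\Big).
\]

\begin{prop}\label{p:upper}
The sequence $(\mu^N,Q^N)$ is exponentially tight, and $\bar I\ge\max\{\If,\Ib\}$. If $\bar I(\mu,Q)<\infty$, then $(\mu,Q)\in\ACE$.
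\end{prop}

\begin{proof}
\emph{Step 1: tightness.} For $\psi\in C_c$, \eqref{mart} gives $\EE e^{N\int\psi\dd Q^N}\le e^{C_\psi N}$. So $Q^N$ is exponentially tight in the vague topology.

For $\varphi\in C_c^\infty(\R^d)$, write the semimartingale decomposition of $\langle\mu^N,\varphi\rangle$ for the process and for its reversal. The two drifts cancel, and
\[
2\langle\mu^N_t-\mu^N_s,\varphi\rangle=(\mathsf M_t-\mathsf M_s)-(\check{\mathsf M}_s-\check{\mathsf M}_t).
\]
Here $\mathsf M$ is a forward and $\check{\mathsf M}$ a backward martingale. Both have jumps at most $C/N$ and, by \eqref{y}, predictable quadratic variation growing at rate at most $C/N$. The exponential maximal inequality gives, for all $\lambda,\eta,h>0$,
\begin{equation}\label{tight}
\PP\Big(\sup_{s\le t\le s+h}|\langle\mu^N_t-\mu^N_s,\varphi\rangle|>\eta\Big)\le4e^{-N(\lambda\eta-C_{\lambda,\varphi}h)} .
\end{equation}
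As $\cP$ is compact, $\mu^N$ is exponentially tight \cite[Ch.~4]{FK}. Its jumps are $O(1/N)$, so $\bar I=\infty$ at discontinuous paths.

\emph{Step 2: the entropies.} If $F$ is continuous on $\mathbb X$ and $\EE e^{NF(\mu^N,Q^N)}\le e^{o(N)}$, then $\bar I\ge F$ by Chebyshev's inequality. By \eqref{mart} and \eqref{sanov} this applies to
\[
F=\langle\mu_0,u\rangle-\mathsf p(u)+\int\psi\dd Q-\int(e^\psi-1)\dd A_\mu .
\]
The supremum over $u$ and $\psi$ is $\If$. Using $\Lb$ instead gives $\bar I\ge\Ib$. Since $\sD_T(\mu)\le2\Ent(Q|A_\mu)+2\Ent(Q|A_\mu^\dagger)$, the Fisher information is finite wherever $\bar I$ is.

\emph{Step 3: the continuity equation.} Take symmetric $\zeta_n\in C_c(\Omega;[0,1])$, eventually equal to $1$ on each compact set, and put $\psi=-\zeta_n\dn\varphi$. Then
\[
\tfrac12\big(\Lf_{0,T}(\varphi,\psi)+\Lb_{0,T}(-\varphi,\psi)\big)=[\varphi]_0^T-\int\zeta_n\dn\varphi\dd Q^N-\int\big(\cosh((1-\zeta_n)\dn\varphi)-1\big)\dd A^N .
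\]
By \eqref{y}, the last integral is bounded by a deterministic sequence $\eps_n\to0$. By \eqref{mart} and the Cauchy--Schwarz inequality, the principle of Step~2 applies to the first two terms minus $\eps_n$.

Suppose $\bar I(\mu,Q)<\infty$. By Lemma~\ref{l:net}, $\int\zeta_n\dn\varphi\dd Q=\int\zeta_n\dn\varphi\dd j\to\int\dn\varphi\dd j$. So the difference of the two sides of \eqref{CE} is at most $\bar I(\mu,Q)$ for every $\varphi$. Being linear in $\varphi$, it vanishes.
\end{proof}

\section{The lower bound at regular pairs}\label{s4}

\begin{definition}
A pair $(f,q)$, with $a=A_f$, is \emph{regular} if the following hold.
\begin{enumerate}
\item $f=\chi e^g$, where $\chi$ is a positive multiple of some $M_\vartheta$ and $g\in C_c^\infty([0,T]\times\R^d)$. Each $f_t$ has moments $(1,0,d)$.
\item $q=\sqrt{aa^\dagger}\,e^\psi$ for some $\psi\in C_c([0,T]\times\Omega)$.
\item $\partial_tf=\dv\big(q-\sqrt{aa^\dagger}\big)$.
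\end{enumerate}
\end{definition}

\begin{prop}\label{p:lower}
If $U$ is a neighbourhood of a regular pair $(f,q)$, then
\[
\liminf_N\frac1N\log\PP\big((\mu^N,Q^N)\in U\big)\ge-\If(f,q).
\]
\end{prop}

\begin{proof}
Since $\dn\log\chi=0$, we have $q=e^\xi a$ with $\xi=\frac12\dn g+\psi$. Define a probability measure
\[
\tilde\PP=Z\,\PP,\qquad Z=z_N^{-1}\exp N\big(\langle\mu^N_0,g_0\rangle+\Lf_{0,T}(g/2,\psi)\big),\qquad z_N=\int e^{N\langle\mu^N,g_0\rangle}\dd\alpha_N .
\]
We have $\EE Z^2\le e^{CN}$. So by \eqref{tight} the laws of $\mu^N$ under $\tilde\PP$ are tight, and their limits are carried by continuous paths.

On $\cP$, the quantity $\langle\mu,\log\chi\rangle$ is smallest when the second moment equals $d$. Hence there is a constant $C_0$, independent of $t$, such that
\begin{equation}\label{static}
\sE(\mu)-\langle\mu,g_t\rangle\ge\Ent(\mu|f_t)+C_0\qquad\text{for all }\mu\in\cP,
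\end{equation}
with equality at $\mu=f_t$. In particular $\mathsf p(g_0)=-C_0$.

\smallskip
\emph{Claim: $\mu^N\to f$ in $\tilde\PP$-probability.} Set
\[
\phi_t(v,v_*)=\frac12\int e^{\dn g/2}\big(e^{\psi^\dagger}-e^\psi\big)B\dd\sigma=\frac1{2f(v)f(v_*)}\int(q^\dagger-q)\,b\dd\sigma .
\]
This function is continuous, compactly supported, and invariant under $v\leftrightarrow v_*$. By \eqref{div} and condition (3), $\partial_tg(v)=2\int\phi_t(v,v_*)f_t(v_*)\dd v_*$. Also $\langle f_t\otimes f_t,\phi_t\rangle=0$. Therefore
\[
\mathcal R_t(\mu):=\int_0^t\big(\langle\mu_r\otimes\mu_r,\phi_r\rangle-\langle\mu_r,\partial_rg_r\rangle\big)\dd r=\int_0^t\big\langle(\mu_r-f_r)^{\otimes2},\phi_r\big\rangle\dd r .
\]
The singular parts of $\Lf$ and $\Lb$ coincide, and the definitions give
\[
\langle\mu^N_0,g_0\rangle+\Lf_{0,t}(g/2,\psi)=\langle\mu^N_t,g_t\rangle+\Lb_{0,t}(g/2,\psi)+\mathcal R_t(\mu^N).
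\]
By the martingale property after time $t$ and \eqref{mart}, for $u\in C_0(\R^d)$,
\[
\tilde\EE\exp N\big(\langle\mu_t^N,u\rangle-\mathcal R_t(\mu^N)\big)=z_N^{-1}\int e^{N\langle\mu^N,g_t+u\rangle}\dd\alpha_N .
\]
By Chebyshev's inequality and \eqref{sanov}, any limit in law $\mu$ of $\mu^N$ satisfies, almost surely,
\[
\langle\mu_t,u\rangle-\mathcal R_t(\mu)\le\mathsf p(g_t+u)+C_0 .
\]
By continuity this holds for all $t$ and $u$ simultaneously. Taking the supremum over $u$ and using \eqref{static}, we find $\Ent(\mu_t|f_t)\le\mathcal R_t(\mu)$. Pinsker's inequality then gives
\[
\|\mu_t-f_t\|_{\rm TV}^2\le2\|\phi\|_\infty\int_0^t\|\mu_r-f_r\|_{\rm TV}^2\dd r .
\]
Gr\"onwall's lemma proves the claim.

\smallskip
By Girsanov's theorem, the compensator of $Q^N$ under $\tilde\PP$ is $e^\xi A^N$. By \eqref{y}, the compensated integral of a function bounded by $Cy$ has variance $O(1/N)$. The claim therefore gives $Q^N\to q$ in probability. By \eqref{ito},
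\[
\frac1N\log Z=\langle\mu^N_0,g_0\rangle-\frac1N\log z_N+\int\xi\dd(Q^N-e^\xi A^N)+\int\ell(e^\xi)\dd A^N .
\]
Since $\ell(e^\xi)\le Cy^2$, this converges in probability to $\langle f_0,g_0\rangle+C_0+\Ent(q|a)=\If(f,q)$. The result follows from $\PP(\,\cdot\,)=\tilde\EE[Z^{-1};\,\cdot\,]$.
\end{proof}

\section{Approximation by regular pairs}\label{s5}

The main result of this section is the following.

\begin{prop}\label{p:approx}
If $I(\mu,Q)<\infty$, there are regular pairs $(f^n,q^n)\to(\mu,Q)$ in $\mathbb X$ with
\[
\limsup_n\If(f^n,q^n)\le I(\mu,Q).
\]
\end{prop}

We make three successive approximations, in Sections~\ref{ss:smooth}--\ref{ss:reg}. Each converges in $\mathbb X$ and does not increase $\If$ in the limit, so a diagonal argument gives the proposition. We first construct the tool that repairs the errors.

\subsection{A right inverse of the collision divergence}

\begin{lemma}\label{l:inverse}
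There are a compact set $\cK_0\subset\Omega$ and a constant $C$ with the following property. For $R\ge1$ and $S\in L^1(B_R)$ with zero moments, there is a function $\cB_RS\ge0$, supported in $R\cK_0$, such that
\[
\dv\cB_RS=S,\qquad\int\cB_RS\dd m\le C\|S\|_1,\qquad\int\Y(\cB_RS)\dd m\le C\int\Y(S)\dd v .
\]
The map $\cB_R$ is positively homogeneous. If $S_t(v)$ is measurable, or continuous, on $[0,T]\times\R^d$, then so is $\cB_RS_t(c)$ on $[0,T]\times\Omega$.
\end{lemma}

\begin{proof}
Let $R=1$. Let $\varpi$ be the $O(d)$-invariant probability on orthonormal pairs, and put $\mathrm d\mathfrak n=\mathrm dv\dd l_1\dd l_2\dd\varpi$ in the coordinates of \eqref{rect}. By invariance, $\mathrm d\mathfrak n/\mathrm dm$ is a continuous positive function of $(|z|,\theta)$ on $\{\theta\in J\}$. Fix a probability density $\omega\in C_c^\infty((0,\infty)^2)$ supported where $\theta\in J$. We first build a signed flux with respect to $\mathfrak n$, without imposing exchange invariance.

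\emph{Step 1: reduction to a smooth source.} Put $W_1=-S(v)\omega(l_1,l_2)$. Then
\[
\int\dn\varphi\,W_1\dd\mathfrak n=\int\varphi\,(S-k*S)\dd v .
\]
Here $k$ is the law of $l_1e_1$, plus the law of $l_2e_2$, minus the law of $l_1e_1+l_2e_2$, under $\omega\otimes\varpi$. These laws are radial, with smooth compactly supported densities. So $S_1=k*S$ is smooth, is supported in a fixed open cube $D$, has zero moments, and satisfies $\|S_1\|_{C^3}\le C\|S\|_1$.

\emph{Step 2: a traceless double divergence.} Fix a product function $\rho\in C_c^\infty(D)$ with integral one. Integrating in one variable at a time, we can write every $u\in C_c^\infty(D)$ as $(\int u)\rho+\sum_i\partial_iT_iu$, with linear operators $T_i$ on $C_c^\infty(D)$ that are bounded in each $C^j$ norm. Applying this three times gives
\[
S_1=\sum_{|\alpha|\le2}c_\alpha\partial^\alpha\rho+\sum_{|\alpha|=3}\partial^\alpha u_\alpha .
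\]
Since $S_1$ has zero moments, $c_\alpha=0$ for $|\alpha|\le1$, and the polynomial $\sum_{|\alpha|=2}c_\alpha X^\alpha$ is harmonic. Every cubic monomial lies in the ideal generated by the harmonic quadratics: either it is a multiple of $X_iX_j$ with $i\ne j$, or it is $X_i^3=X_i(X_i^2-X_j^2)+X_j(X_iX_j)$. Hence $S_1=\sum\partial_i\partial_jE_{ij}$, where $E$ is a symmetric traceless matrix field supported in $D$, linear in $S$, with $\|E\|_{C^2}\le C\|S\|_1$.

\emph{Step 3: from derivatives to collisions.} By $O(d)$-invariance there is $c_d>0$ such that
\[
\int(e_1\cdot Ee_2)(e_1\cdot He_2)\dd\varpi=c_d\operatorname{tr}(EH)
\]
for symmetric matrices $H$ and symmetric traceless $E$. Put
\[
W_2=-c_d^{-1}\partial_{l_1}\partial_{l_2}\big[\omega(l_1,l_2)\,e_1\cdot E(v+l_1e_1+l_2e_2)e_2\big].
\]
Integrating by parts in $l_1,l_2$ and using \eqref{rect}, we get $\int\dn\varphi\,W_2\dd\mathfrak n=\int\operatorname{tr}(ED^2\varphi)\dd v=\int\varphi S_1\dd v$.

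\emph{Conclusion.} The function $W=(W_1+W_2)\,\mathrm d\mathfrak n/\mathrm dm$ has divergence $S$. It is supported in a fixed compact set, and $|W|\le C(|S(v)|+\|S\|_1)$. Let $\cB_1S$ be the average of $W_++(W_-)^\dagger$ over the exchange of the particles. It has the same divergence, and the bounds follow from \eqref{Y} and Jensen's inequality.

For $R>1$ put $\cB_RS(c)=\cB_1[R^{-d}S(R\,\cdot)](c/R)$. Since $m$ scales by $R^{2d}$ and $R^d\Y(R^{-d}x)\le\Y(x)$, the constants do not increase.
\end{proof}

\subsection{Smoothing}\label{ss:smooth}
Let $A=A_\mu$, let $k,x$ be as in Lemma~\ref{l:net}, and put
\[
\iota(t)=\int\Y(x)\dd A_{\mu_t},\qquad\iota\in L^1(0,T).
\]
For $0<\eps<1/2$ let $\varkappa=\sqrt{1-2\eps^2}$, and define
\[
f_t(u)=\int M_{\eps^2}(u-\varkappa v)\,\mu_t(\mathrm dv),\qquad\Delta_c(u)=\dn\big[M_{\eps^2}(u-\varkappa\,\cdot)\big](c).
\]
Then $f_t$ has mean zero and second moment at most $(1-\eps^2)d$. Also $\sE(f_0)\le\sE(\mu_0)-d\log\varkappa$, and $f\to\mu$ uniformly in time as $\eps\to0$. By \eqref{CE} and \eqref{rect},
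\begin{equation}\label{dtf}
\partial_tf_t=\int\Delta_c\,x\dd A_{\mu_t},\qquad\|\Delta_c\|_{W^{n,1}}+\|\Delta_c\|_{C^n}\le C_{\eps,n}\,y(c)\quad\text{for every }n.
\end{equation}
Split $\mu_t\otimes\mu_t$ according to $|z|>\eps$, $0<|z|\le\eps$ and $z=0$, and write $\one^+,\one^-$ for the first two indicators. Correspondingly, $a=A_f$ splits as $a^++a^-+a^0$. The function $a^0$ depends only on $(w,r)$, so it is symmetric.

\medskip
\paragraph{\bf A random rotation of collisions}
Let $c=(w,r,\sigma_0,\sigma)$. Take three independent objects: a $d$-dimensional Bessel process $\rho$ started at $\varkappa r$; a Brownian motion $(O_t)$ on $SO(d)$ started at the identity, generated by half the sum of the squares of the infinitesimal coordinate rotations; and $\zeta\sim M$. With $h=\eps^2/2$ and $O=O_{\int_0^h\rho^{-2}}$, put
\[
\tilde c=(\varkappa w+\sqrt h\,\zeta,\ \rho_h,\ O\sigma_0,\ O\sigma).
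\]
We write $\mathsf E$ for the expectation over this randomness. By the skew-product representation of Brownian motion \cite[\S7.15]{IM}, $\rho_hOe$ has the law of $\varkappa re+\sqrt h\,\zeta$ for \emph{every} unit vector $e$. This has three consequences.
\begin{itemize}
\item The incoming pair of $\tilde c$ is $\varkappa(v,v_*)$ plus a centred Gaussian of covariance $\eps^2\mathrm{Id}$, and likewise for the outgoing pair.
\item The transition preserves $\theta$ and commutes with $\dagger$ and with the exchange.
\item It preserves the conditional measure $b\dd\sigma$ given the incoming pair, because $O$ does not depend on $\sigma$.
\end{itemize}
Let $\lambda=\Phi(\tilde c)/\Phi(c)$. For $u(t,c,\tilde c)\ge0$, let $\mathsf Tu$ be the density of the measure $\psi\mapsto\int\mathsf E[u\,\psi(t,\tilde c)]\dd A$. The properties above give $a^\pm=\mathsf T(\lambda\one^\pm)$.

Since $|\gamma|<d$, there is $p_0>1$ such that $\mathsf E[\lambda^{p_0}+\lambda^{-p_0}]\le C$ for $|z|>\eps$. If $\gamma\le0$, then $\mathsf E\lambda\le C$ for all $z$. For fixed $c$, we have $\tilde c\to c$ and $\lambda\to1$ in probability as $\eps\to0$.

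\medskip
\paragraph{\bf Collisions with $|z|>\eps$}
Put
\[
p^+=\mathsf T(x\one^+),\qquad q^+=p^++\mathsf T(\lambda k\one^+).
\]
The last term is symmetric because $kA$ is. Only this term is multiplied by $\lambda$, which keeps the cost finite without changing the net flux. By Jensen's inequality,
\[
\Ent(q^+|a^+)\le\int\mathsf E\big[\lambda\,\ell(k+x/\lambda)\big]\one^+\dd A .
\]
By \eqref{Y}, $\lambda\ell(k+x/\lambda)\le4\lambda\Y(k-1)+4(1+\lambda^{-1})\Y(x)$. Uniform integrability in $\lambda$, Lemma~\ref{l:net} and dominated convergence give
\begin{equation}\label{far}
\limsup_{\eps\to0}\Ent(q^+|a^+)\le\Ent(Q|A).
\end{equation}
In the same way, $\int a_t^+\Y(p_t^+/a_t^+)\dd m\le C\iota(t)$.

We also have $q^+\to Q$ vaguely. Indeed, let $\psi\in C_c$ be supported in $\{\theta\ge\delta,|z|\ge\delta\}$. On $\{\theta\ge\delta,|z|>\delta/2\}$ the measure $Q$ is finite, and dominated convergence applies. The set $\{\theta\ge\delta,\eps<|z|\le\delta/2\}$ has $Q$-mass $O(\eps^{-4})$, and from there $\tilde c$ reaches the support of $\psi$ with probability exponentially small in $\eps^{-2}$.

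\medskip
\paragraph{\bf Collisions with $|z|\le\eps$}
For $\gamma<0$ the smoothed rate is too small to carry these collisions. We replace them by fewer collisions with large angles.

Fix a compact interval $J'\subset J$ of positive length, and let $H(v)=(e_1\cdot v)(e_2\cdot v)$ with $e_1\perp e_2$. This polynomial is harmonic, and $H(v)+H(v_*)=2H(w)+2r^2H(\sigma_0)$. By the Funk--Hecke formula, $\int_{\{\theta\in J'\}}\dn H\,b\dd\sigma=-c_1H(z)$ with $c_1>0$. Moreover $\int H(v-v_*)M(v_*)\dd v_*=H(v)$. So \eqref{div} gives
\[
\dv\big(\dn H\,M(v)M(v_*)\one_{J'}(\theta)\big)=2c_1HM=2c_1\,e_1\cdot D^2M\,e_2 .
\]
Now \eqref{rect} expresses $\Delta_c$ as an integral, over a rectangle of area at most $\theta|z|^2$, of translates of $-\varkappa^2e_1\cdot D^2M_{\eps^2}e_2$. Rescale, translate and integrate the flux above, and replace the resulting antisymmetric function by twice its positive part. We obtain $W_c\ge0$ with $\dv W_c=\Delta_c$ and
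\begin{equation}\label{Wc}
W_c(\tilde c)\le C\theta\frac{|z|^2}{\eps^2}\,e^{C|Z|}\,G_c(\tilde c)\,\one_{J'}(\tilde\theta).
\end{equation}
Here $G_c(\tilde c)=M_{\eps^2}(\tilde v-\varkappa v)M_{\eps^2}(\tilde v_*-\varkappa v_*)$ and $Z=(\tilde v-\varkappa v,\tilde v_*-\varkappa v_*)/\eps$. We used that the rectangle has diameter at most $\eps$. All four one-velocity marginals of $W_cm$ have densities bounded by $C_\eps y(c)$.

Put $p_t^-=\int W_c\,x\one^-\dd A_{\mu_t}$ and $\bar x(t,v,v_*)=\int\theta x\,b\dd\sigma$. Jensen's inequality for the finite measure $\theta^2b\dd\sigma$, together with \eqref{Y}, gives $\Y(\bar x)\le C\int\Y(x)b\dd\sigma$. We have $a_t^-=\Phi(\tilde c)\int G_c\one^-\dd\mu_t^{\otimes2}$, and $\mathsf E[e^{C|Z|}/\Phi(\tilde c)]\le C'\eps^{-\gamma}$ for $|z|\le\eps$. By Jensen's inequality, \eqref{Wc} and \eqref{Y},
\begin{equation}\label{near}
\int a_t^-\Y(p_t^-/a_t^-)\dd m\le C\int\Y(\bar x)\,\Phi\Big[\Big(\frac{|z|}\eps\Big)^2+\Big(\frac{|z|}\eps\Big)^{4+\gamma}\Big]\one^-\dd\mu_t^{\otimes2}\le C\int\Y(x)\one^-\dd A_{\mu_t}.
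\end{equation}
The time integral of the right-hand side tends to zero with $\eps$.

Next we show that $\Hel(a^-,a^{-\dagger})\to0$. If $\gamma\le0$, Jensen's inequality and $\mathsf E\lambda\le C$ bound it by $C\Hel(\one^-A,\one^-A^\dagger)$, which tends to zero because $\sD_T(\mu)<\infty$. If $\gamma>0$, apply Lemma~\ref{l:fisher} with $L=\eps$, $\alpha=\nu$ and $\delta=\pi$ to the Gaussian mixture $G=a^-/\Phi$. By convexity of $G\mapsto|\nabla\sqrt G|^2$, the bound is $C\eps^\gamma$.

\medskip
\paragraph{\bf The smoothed pair}
Put
\[
q=q^++\big(p^-+\sqrt{a^-a^{-\dagger}}\big)+a^0,\qquad p=p^++p^- .
\]
Subadditivity, \eqref{geo}, \eqref{far} and \eqref{near} give $\limsup_{\eps\to0}\Ent(q|a)\le\Ent(Q|A)$. On compact sets the mass of $a^-+a^0$ tends to zero. By $k\le\ell(k)+2$, so does the mass of $q-q^+$. Hence $q\to Q$.

For the next step we record three properties, valid for $\delta<\min J'$:
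\begin{itemize}
\item[(a)] $q-p$ is symmetric, and $\int a_t\Y(p_t/a_t)\dd m\le C\iota(t)$.
\item[(b)] $\partial_tf_t=\int_{\{\theta<\delta\}}\Delta_c\,x\one^+\dd A_{\mu_t}+\dv(p_t\one_{\{\theta\ge\delta\}})$.
\item[(c)] The one-velocity marginals of $p_t\one_{\{\theta\ge\delta\}}m$ are bounded by $C_\eps(\iota(t)+\delta^{-\nu})$.
\end{itemize}
For (c), note that the marginals of $p_t^+\one_{\{\theta\ge\delta\}}m$ are Gaussian mixtures of mass $\int_{\{\theta\ge\delta\}}x\one^+\dd A_{\mu_t}$, and use \eqref{young}.

\subsection{Truncation and the energy reservoir}
Fix $\eps$. From now on constants may depend on it, and $R$ is large. Choose $n$ with $n(d+\gamma)\ge2$, and let
\[
\Gamma=\{\theta\ge R^{-1},\ |z|\ge R^{-n},\ |v|^2+|v_*|^2\le R^2\},\qquad\Gamma'=\{\theta\ge R^{-1}\}\setminus\Gamma .
\]
Both sets are symmetric, and $\Gamma$ is compact. We have $\int_{\{\theta\ge1/R\}}b\dd\sigma\le CR^\nu$. So for any bounded probability density $u$ with second moment at most $d$,
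\begin{equation}\label{big}
A_u(\Gamma)\le CR^\nu,\qquad A_u(\Gamma')\le CR^\nu\big(R^{\gamma_+-2}+R^{-n(d+\gamma)}\big)\le CR^{-\beta},
\end{equation}
where $C$ depends on $\|u\|_\infty$.

Let $\eta=\eta_1(\cdot/R)$, where $0\le\eta_1\le1$, $\eta_1=1$ on $B_1$, and $\sqrt{\eta_1}$ is smooth and supported in $B_2$. The error made by keeping only the collisions in $\Gamma$ is
\[
S_t=\eta\,\partial_tf_t-\dv(p_t\one_\Gamma)=\eta\Big[\int_{\{\theta<1/R\}}\Delta_c\,x\one^+\dd A_{\mu_t}+\dv(p_t\one_{\Gamma'})\Big].
\]
Here we used (b) and the fact that $\dv(p_t\one_\Gamma)$ is supported in $B_R$.

\medskip
\paragraph{\bf Claim 1}
\emph{We have $\|S_t\|_\infty\le C(\iota(t)+R^\nu)$, and}
\begin{equation}\label{claim}
\lim_{R\to\infty}\int_0^T\|S_t\|_1\log(R+\iota(t))\dd t=0 .
\end{equation}

The first bound follows from \eqref{dtf}, \eqref{young} and (c). For the second, start from
\[
\|S_t\|_1\le C\int_{\{\theta<1/R\}}xy\dd A_{\mu_t}+4\int_{\Gamma'}p_t\dd m .
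\]
Apply \eqref{young} to $(x,y)$ and to $(p/a,1)$, with $K_t=(R^\beta+\iota(t))^{1/2}$. By \eqref{y} and \eqref{big},
\[
\|S_t\|_1\log K_t\le C\int_{\{\theta<1/R\}}\Y(x)\dd A_{\mu_t}+C\int_{\Gamma'}a_t\Y(p_t/a_t)\dd m+CR^{-\beta}K_t(\log K_t)^2 .
\]
The time integrals of the first two terms tend to zero by (a) and dominated convergence. The last term is at most $CR^{-\beta}(R^{3\beta/4}+\iota(t)^{3/4})$. Since $\log(R+\iota(t))\le C\log K_t$, the claim follows.

\medskip
\paragraph{\bf The reservoir}
Let $\rho$ be a radial probability density with $\sqrt\rho$ smooth and supported in $B_1$, and let $\rho_2$ be its second moment. Put
\[
L=\frac{\eps^2R}{4d},\qquad\rho^L=L^{-d}\rho(\cdot/L),\qquad\tau=\frac{3d}{\rho_2L^2},\qquad\chi=R^{-3}M_{R^2}.
\]
For a function $u$ with moments $(m_0,m_1,m_2)$, define
\[
\Pi u=(m_0-\kappa_0)\rho+(\kappa_0+\kappa_1\cdot v)\rho^L,\qquad\kappa_0=\frac{m_2/\rho_2-m_0}{L^2-1},\quad\kappa_1=\frac{d\,m_1}{\rho_2L^2}.
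\]
The map $\Pi$ is linear and preserves moments. If $u$ is supported in $B_{2R}$, then $\|\Pi u\|_1+\|\Pi u\|_\infty\le C\|u\|_1$. Set
\[
\tilde f_t=\chi+(1-\tau)\eta f_t+\Pi\big(M-\chi-(1-\tau)\eta f_t\big),
\]
so that $\tilde f_t$ has moments $(1,0,d)$.

The argument of $\Pi$ has moments
\[
m_0\in[\tau-R^{-3},\tau+dR^{-2}],\qquad|m_1|\le d/R,\qquad m_2\in[d\eps^2-d/R,\,d].
\]
For large $R$ this gives $d\eps^2/(2\rho_2L^2)\le\kappa_0\le2d/(\rho_2L^2)\le m_0$ and $|\kappa_1|L\le\kappa_0/2$. So the last term of $\tilde f_t$ is nonnegative, is supported in $B_R$, and has mass $O(R^{-2})$.

The densities $\tilde f_t$ are uniformly bounded and converge to $f_t$ in $L^1$, uniformly in $t$. As their second moments are bounded, $\sE(\tilde f_0)\to\sE(f_0)$. Since $|\nabla\sqrt u|^2$ is subadditive in $u$ and $f_t$ is a Gaussian mixture,
\begin{equation}\label{wfisher}
\sup_{R,t}\int\langle v\rangle^2\big(\tilde f_t+|\nabla\sqrt{\tilde f_t}|^2\big)\dd v<\infty .
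\end{equation}

\paragraph{\bf The flux}
Let $\tilde a=A_{\tilde f}$ and
\[
W_t=(1-\tau)\,\cB_{2R}(S_t-\Pi S_t),\qquad\tilde q=(1-\tau)q\one_\Gamma+\sqrt{\tilde a\tilde a^\dagger}\,\one_{\Gamma^c}+W .
\]
Since $\dv(p_t\one_\Gamma)$ has zero moments and $q-p$ is symmetric,
\begin{equation}\label{balance}
\partial_t\tilde f=(1-\tau)\big[\dv(p\one_\Gamma)+S-\Pi S\big]=\dv\big(\tilde q-\sqrt{\tilde a\tilde a^\dagger}\big).
\end{equation}
Every compact subset of $\Omega$ lies in $\Gamma$ for large $R$, and the mass of $W$ tends to zero by \eqref{claim}. So $\tilde q\to q$.

\medskip
\paragraph{\bf Claim 2}
\emph{We have $\limsup_{R\to\infty}\Ent(\tilde q|\tilde a)\le\Ent(q|a)$.}

Let $\underline a=\Phi\chi(v)\chi(v_*)$. On the support of $W$ we have $\underline a\ge K^{-1}$ with $K=CR^{2d+10}$. Lemma~\ref{l:inverse}, applied to $K(S_t-\Pi S_t)$, and Claim~1 give
\begin{equation}\label{costW}
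\iint W\log(1+W/\underline a)\dd m\dd t\le C\int_0^T\|S_t\|_1\log(R+\iota(t))\dd t\longrightarrow0 .
\end{equation}

On $B_R$, the difference $\tilde f-(1-\tau)f$ is at least $\chi$ and has mass $O(R^{-2})$. So on $\Gamma$ the function $a'=\tilde a-(1-\tau)^2a$ satisfies $a'\ge\underline a$ and $\int_\Gamma a'_t\dd m\le CR^{\nu+\gamma_+-2}=CR^{-\beta}$. By subadditivity, on $\Gamma$,
\[
\ell(\tilde q|\tilde a)\le\ell\big((1-\tau)q\,\big|\,(1-\tau)^2a\big)+\ell(W|a')\le\ell(q|a)+\tau q+W\log(1+W/\underline a)+a' .
\]
By \eqref{big} and $q\le\ell(q|a)+2a$, the integral of $\tau q$ over $[0,T]\times\Gamma$ is $O(R^{\nu-2})$.

On $\Gamma^c$, \eqref{geo} gives
\[
\ell(\tilde q|\tilde a)\le4\big(\sqrt{\tilde a}-\sqrt{\tilde a^\dagger}\big)^2+4W\log(1+W/\underline a).
\]
The integral of the first term over $\Gamma'$ is $O(R^{-\beta})$ by \eqref{big}. Its integral over $\{\theta<1/R\}$ is $O(R^{-\beta})$ as well. To see this, use Lemma~\ref{l:fisher} with length $1$ and $\alpha=2-\gamma_+$, then \eqref{wfisher} and the bound $\int|v-v_*|^{\gamma+\alpha}\tilde f(v_*)\dd v_*\le C\langle v\rangle^2$. Together with \eqref{costW}, this proves the claim.

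\subsection{Regularization of the tilt}\label{ss:reg}
Fix $R$. Then $\tilde q=\sqrt{\tilde a\tilde a^\dagger}$ outside a compact subset of $\Omega$. Let $\cK$ be a compact symmetric neighbourhood of that set. On $\cK$ the function $\tilde a$ is bounded above and away from zero, so $\Y(\tilde q)$ is integrable on $[0,T]\times\cK$.

We say that $u_n\to u$ in $L^\Y$ if $\int\Y(u_n-u)\to0$. By the doubling property in \eqref{Y}, continuous functions are dense and mollification converges in this sense. By \eqref{div} and Jensen's inequality, $\dv$ is continuous in $L^\Y$ on functions supported in $\cK$. In particular $\partial_t\tilde f\in L^\Y$, by \eqref{balance}.

The function $\tilde f-\chi$ is nonnegative and supported in $B_{2R}$. By \eqref{dtf} it is absolutely continuous in time with values in every $C^n$. Extend $\tilde f$ by constants outside $[0,T]$ and mollify in time. This gives densities $f^n=\chi e^{g^n}$ with moments $(1,0,d)$ and $g^n\in C_c^\infty$. The $g^n$ converge in $C([0,T];C^2)$, and $\partial_tf^n\to\partial_t\tilde f$ in $L^\Y$.

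Choose $\psi^n\in C_c([0,T]\times\Omega)$, supported in $[0,T]\times\cK$, with $e^{\psi^n}\to\tilde q/\sqrt{\tilde a\tilde a^\dagger}$ in $L^\Y$. With $a^n=A_{f^n}$, put
\[
S^n=\partial_tf^n-\dv\big(\sqrt{a^na^{n\dagger}}\,(e^{\psi^n}-1)\big).
\]
These functions are continuous, have zero moments, and are supported in a fixed ball $B_{R'}$. By \eqref{balance} they tend to zero in $L^\Y$. By Lemma~\ref{l:inverse}, the flux
\[
q^n=\sqrt{a^na^{n\dagger}}\,e^{\psi^n}+\cB_{R'}S^n
\]
makes $(f^n,q^n)$ a regular pair, and $q^n\to\tilde q$ in $L^\Y$ on a fixed compact set. Outside that set, $\ell(q^n|a^n)=a^n\ell(e^{\dn g^n/2})\le C\tilde a\,y^2$. Vitali's theorem and dominated convergence give $\If(f^n,q^n)\to\If(\tilde f,\tilde q)$. This completes the proof of Proposition~\ref{p:approx}.\qed

\section{Proofs of Main Theorems \ref{T1} and \ref{T2}}\label{s6}

\begin{proof}[Proof of Main Theorem~\ref{T1}]
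Propositions~\ref{p:lower} and~\ref{p:approx} give the lower bound with $I$ on all open sets. In particular $\bar I\le I$. Proposition~\ref{p:upper} gives $\bar I\ge I$, so $I=\bar I$ is lower semicontinuous. The upper bound with $\bar I$ holds on compact sets by a finite covering. Exponential tightness extends it to closed sets and shows that $I$ is good \cite[Lemma~1.2.18]{DZ}.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{T2}]
Let $I(\mu,Q)<\infty$. Then $\Ib\le\bar I=\If$ at $(\mu,Q)$. The reversed pair $(\mu_{T-t},Q^\dagger_{T-t})$ therefore lies in $\ACE$ and has finite rate. Applying the same inequality to it gives
\begin{equation}\label{rev}
\If(\mu,Q)=\Ib(\mu,Q).
\end{equation}

Let $q,a,\bar a,j$ denote densities of $Q,A_\mu,\bar A_\mu,j$ with respect to a common symmetric measure. Pointwise,
\[
\ell(q|a)+\ell(q|a^\dagger)=2\ell(q|\bar a)+\big(\sqrt a-\sqrt{a^\dagger}\big)^2,
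\]
and
\[
\min_{q-q^\dagger=2j}\big\{\ell(q|\bar a)+\ell(q^\dagger|\bar a)\big\}=\tfrac12\bar a\,\Psi(2j/\bar a),
\]
with the minimum attained at $q=j+\sqrt{j^2+\bar a^2}$. Hence $\frac12(\If+\Ib)\ge\sE(\mu_0)+\frac12\sL_T$ for every $Q$ with net flux $j$, with equality for this minimizer.

If $\sR_T=\infty$, then \eqref{rev} shows that both sides of \eqref{EDP} are infinite. If $\sR_T<\infty$, the minimizer has $\Ent(Q|A_\mu)<\infty$. It then lies in $\ACE$, and \eqref{rev} gives \eqref{EDP}, with the infimum attained. Consequently $\sL_T\ge0$, with equality exactly when $Q=A_\mu$ has net flux $j$.

Finally, let $\sR_T<\infty$, and apply \eqref{rev} to the minimizer on $[0,t]$. It gives $\sE(\mu_t)<\infty$ and
\[
\sE(\mu_t)-\sE(\mu_0)=\int_{[0,t]\times\Omega}\big(\ell(q|a)-\ell(q|a^\dagger)\big).
\]
The integrand is integrable, and its symmetric part is $j\log(a^\dagger/a)=j\,\dn\log f$.
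\end{proof}

\section{Proof of Main Theorem \ref{T3}}\label{s7}

Let $\kappa=\gamma+2s$. The constant path $M_\vartheta$, with flux $A_{M_\vartheta}$, lies in $\ACE$ and has $I=\sE(M_\vartheta)=\frac d2\log\frac1\vartheta$. If $\kappa<2$, Assumption~\ref{ass} holds, and Main Theorem~\ref{T1} gives the first case.

Let $\kappa\ge2$. Identity \eqref{mart} remains valid, because velocities are bounded for fixed $N$. Fix a nonzero radially nonincreasing $\varphi\in C_c^\infty(\R^d)$ supported in $B_1$, and put
\[
h(v,v_*)=\pv\!\int\big(\varphi(v')-\varphi(v)\big)B\dd\sigma,\qquad\mathcal H_\eta(\mu)=\pv\!\int\big(e^{\eta\dn\varphi}-1\big)\dd A_\mu .
\]
Write $m_\kappa(\mu)=\langle\mu,\langle v\rangle^\kappa\rangle$. Since $\int y^2B\dd\sigma\le C\langle z\rangle^\kappa$, for $0<\eta\le1$ we have
\begin{equation}\label{Heta}
\mathcal H_\eta(\mu)\le\eta\langle\mu\otimes\mu,h\rangle+C\eta^2m_\kappa(\mu).
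\end{equation}

\emph{Step 1: the effect of a fast particle.} The function $h$ is continuous, and
\begin{equation}\label{hb}
|h(v,v_*)|\le C\langle v\rangle^{-2s}\langle z\rangle^\kappa .
\end{equation}
For $|v|\le2$ this follows from Taylor's formula. For $|v|>2$, only angles $\theta\ge|v|/|z|$ contribute.

Let $|v_*|\to\infty$ with $v_*/|v_*|\to e$. The substitution $\theta=2l/|z|$ and dominated convergence give, locally uniformly in $v$,
\begin{equation}\label{hlim}
\frac{h(v,v_*)}{|v_*|^\kappa}\longrightarrow C_1\int_0^\infty\!\!\int_{S^{d-1}\cap e^\perp}\big(\varphi(v+l\omega)-\varphi(v)\big)\dd\omega\,\frac{\mathrm dl}{l^{1+2s}},\qquad C_1>0 .
\end{equation}
The convolution $\varphi*M_\vartheta$ is radial, with a strict maximum at the origin. Hence $\bar h(v_*)=\int h(v,v_*)M_\vartheta(v)\dd v$ satisfies $\bar h(v_*)/\langle v_*\rangle^\kappa\to-c_2$ for some $c_2>0$. Also $\langle M_\vartheta,\bar h\rangle=0$, because Maxwellians are stationary.

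\emph{Step 2: states close to $M_\vartheta$.} Let $\mu_n\to M_\vartheta$ weakly, where each $\mu_n$ has finite support and second moment exactly $d$. Put $m_n=m_\kappa(\mu_n)$ and $m_\infty=m_\kappa(M_\vartheta)$. If $\kappa=2$, then $m_n=1+d>m_\infty$. If $\kappa>2$, then $m_n\to\infty$, since otherwise the second moments would converge along a subsequence.

By \eqref{hb}, the region $|v|>L$ contributes $O(L^{-2s}m_n)$ to both $\langle\mu_n\otimes\mu_n,h\rangle$ and $\langle M_\vartheta\otimes\mu_n,h\rangle$. By \eqref{hlim}, the functions $h(\cdot,v_*)/\langle v_*\rangle^\kappa$ form a relatively compact family in $C(B_L)$ for each $L$. Therefore $\langle\mu_n\otimes\mu_n,h\rangle=\langle\mu_n,\bar h\rangle+o(m_n)$.

The function $\bar h+c_2\langle v\rangle^\kappa$ is continuous and $o(\langle v\rangle^\kappa)$. It follows that
\[
\langle\mu_n\otimes\mu_n,h\rangle=-c_2(m_n-m_\infty)+o(m_n).
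\]
By \eqref{Heta}, there are $\eta,c_0>0$, independent of the sequence, such that $\mathcal H_\eta(\mu_n)\le-c_0m_n$ for large $n$.

\emph{Step 3: conclusion.} Let $\mathsf h_\delta$ be the supremum of $\mathcal H_\eta$ over finitely supported $\mu\in\cP$ with second moment $d$ and $\mathsf d(\mu,M_\vartheta)<\delta$. By Step~2, $\lim_{\delta\downarrow0}\mathsf h_\delta\le-c_0$ if $\kappa=2$, and the limit is $-\infty$ if $\kappa>2$.

On the event that defines $\mathcal C_T(\vartheta)$ we have $\Lf_{0,T}(\eta\varphi,0)\ge-C\delta-T\mathsf h_\delta$. By \eqref{mart}, the probability of this event is at most
\[
e^{N(C\delta+T\mathsf h_\delta)}\,\alpha_N\big(\mathsf d(\mu^N,M_\vartheta)<\delta\big).
\]
The microcanonical Sanov theorem gives $\mathcal C_T(\vartheta)\ge\sE(M_\vartheta)-T\lim_{\delta\downarrow0}\mathsf h_\delta$. This proves the remaining two cases. In both, the lower bound of Main Theorem~\ref{T1} fails at $(M_\vartheta,A_{M_\vartheta})$.\qed

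\end{document}
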